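\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\g}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\eng}{\mathsf{eng}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Modulation invariant singular integrals]{Modulation invariant singular integrals\\ beyond the intermediate UMD range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bilinear Hilbert transform, and every trilinear multiplier form singular along a nondegenerate line, is bounded on H\"older triples of noncommutative $L^p$ spaces with exponents in $(2,\infty)$. These triples violate the intermediate UMD condition of Di Plinio--Li--Martikainen--Vuorinen and Amenta--Uraltsev. For this class of multipliers the threshold $2$ cannot be lowered, and we determine the admissible Schatten exponents up to a boundary case. The main tool is the submodularity of the log-determinant, used on the frequency side. For general triples of intermediate UMD spaces, we also enlarge the known range of Lebesgue exponents.
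\end{abstract}
\maketitle

\section{Introduction and main results}

Fix Banach spaces $\X_1,\X_2,\X_3$ and a trilinear form $\Pi$ of norm at most one on their product. Let $\Gamma=\{\xi\in\R^3:\xi_1+\xi_2+\xi_3=0\}$. We study the forms
\[
\Lambda_m(f_1,f_2,f_3)=\int_\Gamma m(\xi)\,\Pi\big(\widehat f_1(\xi_1),\widehat f_2(\xi_2),\widehat f_3(\xi_3)\big)\,d\xi_1d\xi_2,\qquad f_k\in\mathcal S(\R)\otimes\X_k,
\]
whose multiplier satisfies
\begin{equation}\label{e:m}
|\partial^\alpha m(\xi)|\le C_\alpha\dist(\xi,\mathcal C)^{-|\alpha|},\qquad \xi\in\Gamma\setminus\mathcal C,
\end{equation}
for all $\alpha$. Unless stated otherwise, $\mathcal C$ is the line $\Gamma\cap\beta^\perp$, where $\beta\in\Gamma$ is a unit vector with distinct coordinates. The choice $m(\xi)=\sgn(\xi\cdot\beta)$ gives the bilinear Hilbert transform. In the scalar case it was bounded by Lacey and Thiele \cite{LT1,LT2}, and the whole class by Muscalu, Tao and Thiele \cite{MTT}.

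Let $T_m$ be the $\X_3'$-valued bilinear operator dual to $\Lambda_m$. The estimates in question are
\begin{equation}\label{e:bound}
\|T_m(f_1,f_2)\|_{L^p(\R;\X_3')}\lesssim\|f_1\|_{L^{p_1}(\R;\X_1)}\|f_2\|_{L^{p_2}(\R;\X_2)},
\end{equation}
where $1<p_1,p_2\le\infty$ and $1/p=1/p_1+1/p_2>0$. We set $1/p_3=1-1/p$, which may be negative.

\subsection{Main results}
A space is \emph{$q$-intermediate UMD}, $q\ge2$, if it is a complex interpolation space $[\mathcal Y,\mathcal H]_{2/q}$ with $\mathcal Y$ UMD and $\mathcal H$ Hilbert. Hyt\"onen and Lacey \cite{HL} brought this notion into time-frequency analysis. The main theorem of Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV} states that \eqref{e:bound} holds if each $\X_k$ is $q_k$-intermediate UMD and
\begin{equation}\label{e:old}
\sum_{k=1}^3\min\Big\{\frac1{q_k},\ \frac1{q_k-1}\Big(1-\frac1{p_k}\Big)\Big\}>1 .
\end{equation}
This region is an open hexagon, described in \cite{DLMV} by its vertices. It first appeared for the Walsh model \cite{HLP}, and Amenta and Uraltsev \cite{AU} obtained it independently for the bilinear Hilbert transform. It is nonempty only if
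\begin{equation}\label{e:rho}
\rho:=\frac1{q_1}+\frac1{q_2}+\frac1{q_3}-1>0 .
\end{equation}

For the Carleson operator, the intermediate space assumption has recently been removed by Di Plinio \cite{DP}, and in the Walsh case by Chang, Jiao, Os\k{e}kowski and Wu \cite{CJOW}. In the trilinear problem the restriction is essentially sharp as long as $\Pi$ is arbitrary \cite{AU}, so going past it requires using the structure of $\Pi$.

The principal example without lattice structure is the trace form on Schatten classes $S^{t_k}$. There \eqref{e:rho} becomes $\sum_k1/\max\{t_k,t_k'\}>1$, which excludes every H\"older triple. Caspers, Krishnaswamy-Usha and Vos \cite{CKV} pointed out this gap, and showed that the bilinear Hilbert transform does not map $L^{t}(S^{t})\times L^{t'}(S^{t'})$ into $L^1(S^1)$. We know of no earlier positive result for a H\"older triple of Schatten classes. Our first theorem provides such results.

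\begin{thm}\label{t:nc}
Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, let $\Pi(x_1,x_2,x_3)=\tau(x_1x_2x_3)$, and suppose that
\begin{equation}\label{e:loc}
2<p_1,p_2,p_3<\infty,\qquad \frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1 .
\end{equation}
Then every $m$ as in \eqref{e:m} satisfies
\[
|\Lambda_m(f_1,f_2,f_3)|\lesssim\prod_{k=1}^3\|f_k\|_{L^{p_k}(\R;L^{p_k}(\mathcal M))}
\]
with a constant independent of $\mathcal M$. Moreover:
\begin{itemize}
\item[(i)] $\mathcal C$ may be any nonempty closed subset of $\Gamma$ such that, for some $K_0$, $|\xi-\xi'|\le K_0\min_k|\xi_k-\xi_k'|$ for all $\xi,\xi'\in\mathcal C$;
\item[(ii)] for $m(\xi)=\sgn(\xi\cdot\beta)$, the constant is independent of $\beta$.
\end{itemize}
\end{thm}

The lines $\Gamma\cap\beta^\perp$ satisfy the condition in (i). For scalar multipliers singular along Lipschitz curves, see Chen, Hsu and Lin \cite{CHL}. The scalar case of (ii) is the theorem of Grafakos and Li \cite{GL}. For noncommutative $L^p$ spaces we refer to \cite{PX}.

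In contrast with the scalar theory, the number $2$ in \eqref{e:loc} is a true threshold.

\begin{thm}\label{t:sharp}
Let $1<t_1,t_2,t_3<\infty$ with $\sum_k1/t_k\ge1$, let $\Pi$ be the trace form on the spaces $\X_k=S^{t_k}$, and put $\sigma=\min_{j\ne k}(1/t_j+1/t_k)$.
\begin{itemize}
\item[(a)] If $\sigma>1/2$, there are triples \eqref{e:loc} with $p_k\ge t_k$ for all $k$. For each of them, \eqref{e:bound} holds for every $m$ as in \eqref{e:m}.
\item[(b)] If $\sigma<1/2$, then for every $\beta$ there is an $m$ as in \eqref{e:m} such that $\Lambda_m$ is unbounded on $\prod_kL^{p_k}(\R;S^{t_k})$ for all $1\le p_1,p_2,p_3\le\infty$.
\end{itemize}
\end{thm}

For a H\"older triple, the two cases are $\min_kt_k>2$ and $\min_kt_k<2$. Our last result keeps the full generality of \cite{DLMV} and removes the factors $1/(q_k-1)$ from \eqref{e:old}.

\begin{thm}\label{t:umd}
Let $\X_k$ be $q_k$-intermediate UMD, $k=1,2,3$, and let $m$ satisfy \eqref{e:m}. Then \eqref{e:bound} holds whenever
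\begin{equation}\label{e:new}
\sum_{k=1}^3\min\Big\{\frac1{q_k},\ 1-\frac1{p_k}\Big\}>1 .
\end{equation}
\end{thm}

Equivalently, $\rho>0$ and $-1/q_k<1/p_k<1+\rho-1/q_k$ for all $k$. When $\rho>0$, this region is strictly larger than \eqref{e:old} unless $q_1=q_2=q_3=2$. For example, take the triple $(\X,\X',\mathbb C)$ with $\X$ $q$-intermediate and $2<q<4$. Then \eqref{e:new} reads
\[
p_1,p_2>\frac{2q}{q+2},\qquad \frac23<p<\frac q{q-2}.
\]
Thus $p$ goes down to the scalar threshold $2/3$, whereas \eqref{e:old} requires $p>2/(5-q)$.

We do not settle the case $\sigma=1/2$, nor whether the bilinear Hilbert transform itself is bounded when $\sigma<1/2$. For H\"older triples, we treat only Lebesgue exponents equal to the noncommutative ones.

\subsection{Techniques of proof and novelties}
The proof of Theorem \ref{t:nc} uses neither wave packets nor tree selection. Fourier--Schur transference \cite{NR,CKV} turns $\Lambda_m$ into a trilinear Schur multiplier singular along a surface in $\R^3$. A Whitney decomposition then gives a sum of traces of products of three matrix blocks.

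We picture the three blocks as the edges of a triangle, and control their product by a spectral quantity attached to the two edges at each vertex. This idea comes from OpenAI's $L^3$ estimate for the scalar triangular Hilbert transform \cite{OAI}, which is in turn related to Kova\v c's telescoping method \cite{K}. In particular, \eqref{e:mixed} below is a level set variant of the mixed trace inequality of \cite{OAI}. That work evolves the energy $\operatorname{tr}S^{3/2}$ along a heat flow of spatial Gaussian windows.

Here we use sharp frequency blocks and the mutual information associated with $\log\det(1+S)$. The main new point is Proposition \ref{p:pair}: this quantity is almost superadditive over dyadic boxes, with errors that telescope. It remains so when decreasing projections are inserted at the vertices. We can therefore use Cuculescu's stopping times \cite{C}, nested across levels as in \cite{R}, and reach all the exponents \eqref{e:loc}.

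Theorem \ref{t:umd} is independent of this argument and relies on the three main lemmas of \cite{DLMV}. The gain comes from applying them at the two ends of the interpolation scale rather than in $\X_k$. Trees are selected in the Hilbert space, while the UMD end retains the full decay given by the maximal function.

\subsection*{Plan of the paper}
Section \ref{s:model} reduces Theorem \ref{t:nc} to model sums. Section \ref{s:main} bounds these by means of two lemmas, the principal of which is proved in Section \ref{s:info}. Theorems \ref{t:sharp} and \ref{t:umd} are proved in Sections \ref{s:sharp} and \ref{s:umd}.

\section{Frequency-side model sums}\label{s:model}

\subsection{Notation}
We use $\widehat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$. Dyadic intervals are half-open, and $\ch_j(I)$ is the set of the $2^j$ dyadic subintervals of $I$ of length $2^{-j}|I|$.

In Sections \ref{s:model}--\ref{s:info}, $\mathcal N$ is a von Neumann algebra with a finite normal faithful trace $\tau$, not necessarily normalized. We write $\|\cdot\|_p$ for the norm of $L^p(\mathcal N)$ and $\|\cdot\|$ for the operator norm. No implicit constant depends on $\mathcal N$. The index $v\in\{1,2,3\}$ is read modulo $3$ and called a \emph{vertex}.

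For each $v$, fix a finite set $E_v\subset\R$ and mutually orthogonal projections $e^v_x\in\mathcal N$, $x\in E_v$, with sum $1$. Put $e^v_I=\sum_{x\in I\cap E_v}e^v_x$ and $E=E_1\times E_2\times E_3$. For $\mu:\R^3\to\mathbb C$ and $A_v\in\mathcal N$, let
\[
\Theta_\mu(A_1,A_2,A_3)=\sum_{x\in E}\mu(x)\,\tau\big(e^1_{x_1}A_1e^2_{x_2}A_2e^3_{x_3}A_3\big).
\]
We say that $A_v$ is \emph{adjacent} to the vertex $v$ on its left and to the vertex $v+1$ on its right.

\begin{prop}\label{p:schur}
Let $\Sigma\subset\R^3$ be closed and nonempty, with
\begin{equation}\label{e:sigma}
|x_v-y_v|\le K_1\max_{w\ne v}|x_w-y_w|,\qquad x,y\in\Sigma,\quad v=1,2,3.
\end{equation}
Suppose that $\mu=0$ on $\Sigma$, and that off $\Sigma$ it is smooth with $|\partial^\alpha\mu|\le\dist(\cdot,\Sigma)^{-|\alpha|}$ for $|\alpha|\le7$. Under \eqref{e:loc},
\[
|\Theta_\mu(A_1,A_2,A_3)|\lesssim\prod_{v=1}^3\|A_v\|_{p_v},
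\]
with a constant depending only on $K_1$ and the exponents.
\end{prop}

\subsection{Transference}
We first deduce Theorem \ref{t:nc} from Proposition \ref{p:schur}. Let $\mathcal C$ be as in (i). It lies on a Lipschitz graph and hence is null in $\Gamma$, so we may set $m=0$ on $\mathcal C$. Let
\[
Dx=(x_1-x_2,\,x_2-x_3,\,x_3-x_1),\qquad \mu=m\circ D,\qquad \Sigma=D^{-1}\mathcal C .
\]
Then $\dist(Dx,\mathcal C)=\sqrt3\dist(x,\Sigma)$, and \eqref{e:sigma} holds with $K_1=1+2K_0$. Hence the proposition applies to a constant multiple of $\mu$.

By density we may assume that $\widehat f_k\in C_c^\infty(\R)\otimes e\mathcal Me$ for a projection $e$ of finite trace. For $R>0$ and $N\in\mathbb N$, let $\mathcal N=M_N(\mathbb C)\otimes e\mathcal Me$ with the trace $\operatorname{tr}\otimes\tau$. Let $e^v_{a/R}$, $1\le a\le N$, be the diagonal matrix units, and put
\[
A_k=\Big(R^{-1}\widehat f_k\big((a-b)/R\big)\Big)_{a,b=1}^N .
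\]
This is a compression of the operator of multiplication by $f_k^R=\sum_{n\in\Z}f_k(\cdot+nR)$, written in the Fourier basis. Therefore
\[
\|A_k\|_r\le(N/R)^{1/r}\|f_k^R\|_{L^r((0,R);L^r(\mathcal M))},\qquad 2\le r\le\infty .
\]
Indeed, the map from symbol to matrix obeys this bound trivially for $r=\infty$, by Parseval for $r=2$, and by interpolation in between.

For fixed $R$, each $\xi\in\Gamma\cap R^{-1}\Z^3$ in a given compact set equals $Dx$ for $N-O(1)$ points $x\in E$. Multiply the estimate of Proposition \ref{p:schur} by $R/N$ and let $N\to\infty$ to obtain
\[
\Big|R^{-2}\sum_{\xi\in\Gamma\cap R^{-1}\Z^3}m(\xi)\,\tau\big(\widehat f_1(\xi_1)\widehat f_2(\xi_2)\widehat f_3(\xi_3)\big)\Big|\lesssim\prod_{k=1}^3\|f_k^R\|_{L^{p_k}((0,R);L^{p_k}(\mathcal M))}.
\]
On the left is a Riemann sum of a bounded, compactly supported, almost everywhere continuous function. Letting $R\to\infty$ proves the main estimate and (i).

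In case (ii), $\mu(x)=\sgn\big(\sum_v(\beta_v-\beta_{v-1})x_v\big)$. Relabel the projection $e^v_x$ by the number $(\beta_v-\beta_{v-1})x$. The symbol becomes $\sgn(x_1+x_2+x_3)$, to which the proposition applies with $K_1=2$. This proves (ii).

\subsection{Whitney forms}
Let $\W$ be a finite family of pairwise disjoint dyadic cubes $Q=I_1\times I_2\times I_3$. We say that $\W$ has \emph{multiplicity $\kappa$} if, among the dyadic cubes strictly containing a member of $\W$, at most $\kappa$ have the same projection onto any one of the three coordinate planes.

Fix such a family, integers $j_1,j_2,j_3\ge0$ with sum $|j|$, and scalars
\[
|c^v_{Q,L}|\le1,\qquad Q\in\W,\quad L\in\ch_{j_v}(I_v).
\]
A sequence $\g^v=(g^v_k)_{k\in\Z}$ of projections is \emph{adapted} at $v$ if $g^v_k$ commutes with $e^v_I$ for all dyadic $I$ of length $2^k$. For such $I$ we write $g^v_I=g^v_ke^v_I$. An adapted sequence with $g^v_{k+1}\le g^v_k$ for all $k$ is a \emph{stopping sequence}. For adapted sequences define the \emph{Whitney form}
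\[
\Theta[\g^1,\g^2,\g^3](A_1,A_2,A_3)=\sum_{Q\in\W}\tau\big(U^1_QA_1U^2_QA_2U^3_QA_3\big),\qquad U^v_Q=\sum_{L\in\ch_{j_v}(I_v)}c^v_{Q,L}\,g^v_L .
\]
It is additive in each sequence. Let $\one$ be the constant sequence $1$. We will prove that, for some $\eps>0$ depending only on the exponents \eqref{e:loc},
\begin{equation}\label{e:model}
|\Theta[\one,\one,\one](A_1,A_2,A_3)|\lesssim\kappa\,2^{(1-\eps)|j|}\prod_{v=1}^3\|A_v\|_{p_v}.
\end{equation}

\begin{proof}[Proof that \eqref{e:model} implies Proposition \ref{p:schur}]
Let $\W$ consist of those maximal dyadic cubes with $3Q\cap\Sigma=\varnothing$ which meet $E$. They are disjoint and cover $E\setminus\Sigma$. The triple of any strict ancestor of such a cube meets $\Sigma$. By \eqref{e:sigma}, $\W$ has multiplicity $\kappa\lesssim1+K_1$.

Let $Q\in\W$ have side $\ell$. Multiply $\mu$ by a bump function equal to $1$ on $Q$ and supported inside $2Q$, and expand in Fourier series on $2Q$. This gives
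\[
\mu(x)=\sum_{n\in\Z^3}c_{Q,n}\prod_{v=1}^3e^{\pi in_vx_v/\ell}\quad(x\in Q),\qquad |c_{Q,n}|\lesssim(1+|n|)^{-7}.
\]
Approximate the $v$-th exponential by its values at the left endpoints of the intervals in $\ch_{j_v}(I_v)$, and take successive differences in $j_v$. On $I_v$, it becomes a sum over $j_v\ge0$ of functions which are constant on each member of $\ch_{j_v}(I_v)$ and are $O((1+|n|)2^{-j_v})$. Thus $\Theta_\mu$ is a sum over $n$ and $(j_1,j_2,j_3)$ of forms $\Theta[\one,\one,\one]$ with coefficients $O((1+|n|)^{-4}2^{-|j|})$. By \eqref{e:model}, the resulting bounds are summable.
\end{proof}

\section{Proof of Theorem \ref{t:nc}: stopping time estimates}\label{s:main}

It remains to prove \eqref{e:model}. We state the two main lemmas and then combine them.

\subsection{The main lemmas}
Given a stopping sequence $\g^v$ and a dyadic interval $I$ of length $2^k$, put
\begin{equation}\label{e:P}
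P^v_I=\sum_{L\in\ch_{j_v}(I)}g^v_L=e^v_I\,g^v_{k-j_v}.
\end{equation}

\begin{lem}\label{l:stopped}
Let $\g^1,\g^2,\g^3$ be stopping sequences and $b_v=\max_{Q\in\W}\|P^v_{I_v}A_vP^{v+1}_{I_{v+1}}\|$. Then
\[
|\Theta[\g^1,\g^2,\g^3](A_1,A_2,A_3)|\lesssim\kappa\,2^{|j|/2}\sum_{v=1}^3b_v\|A_{v+1}\|_2\|A_{v+2}\|_2 .
\]
\end{lem}

The proof occupies Section \ref{s:info}. The second lemma is Cuculescu's construction \cite{C}. Choose $k_0<k_1$ so that the partition of each $E_v$ by dyadic intervals of length $2^k$ does not change for $k\le k_0$, nor for $k\ge k_1$.

\begin{lem}\label{l:cuc}
For each positive $V\in\mathcal N$ and each vertex there is a stopping sequence $\g$, constant for $k\ge k_1$, such that $g_IVg_I\le g_I$ for all dyadic $I$ and $\tau(1-g_{k_1})\le\tau(V)$.
\end{lem}

\begin{proof}
Let $\mathcal E_kV=\sum_{|I|=2^k}e_IVe_I$. Define
\[
g_{k_0}=1_{[0,1]}(\mathcal E_{k_0}V),\qquad g_k=g_{k-1}1_{[0,1]}\big(g_{k-1}(\mathcal E_kV)g_{k-1}\big)\quad(k_0<k\le k_1),
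\]
and extend the sequence by constants at both ends. It is adapted and decreasing, and $g_k(\mathcal E_kV)g_k\le g_k$. The projections $d_{k_0}=1-g_{k_0}$ and $d_k=g_{k-1}-g_k$, $k_0<k\le k_1$, are mutually orthogonal with sum $1-g_{k_1}$. They satisfy $\tau(d_k)\le\tau(d_k\mathcal E_kV)=\tau(d_kV)$. Summing over $k$ finishes the proof.
\end{proof}

\subsection{Stopping at all levels}
Normalize $\|A_i\|_{p_i}=1$ for $i=1,2,3$. Fix $2<s<\min_ip_i$ and put $\eps=\frac12-\frac1s$. With $\phi(t)=t^s1_{(1,\infty)}(t)$, let
\[
V_n=\sum_{i=1}^3\Big(\phi\big(2^{-n/p_i}|A_i|\big)+\phi\big(2^{-n/p_i}|A_i^*|\big)\Big),\qquad n\in\Z .
\]
Since $s<p_i$, we have $\sum_n2^n\phi(2^{-n/p_i}t)\lesssim t^{p_i}$, and so $\sum_n2^n\tau(V_n)\lesssim1$. Functional calculus also gives
\begin{equation}\label{e:dom}
|B^*|^2\le2^{2n/p_i}(1+V_n),\qquad |B^*|^s\le2^{sn/p_i}(1+V_n),\qquad B\in\{A_i,A_i^*\}.
\end{equation}

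Let $\widetilde\g^{v,n}$ be the sequence given by Lemma \ref{l:cuc} for $V_n$ at the vertex $v$. Choose $n_0$ with $2^{n_0}\tau(1)\le1$. Set $\g^{v,n_0-1}=0$ and, for $n\ge n_0$,
\[
g^{v,n}_k=\bigwedge_{n'\ge n}\widetilde g^{\,v,n'}_k,\qquad r^{v,n}=1-g^{v,n-1}_{k_1},\qquad \omega_n=2^n\Big(\tau(V_n)+\sum_{v=1}^3\tau(r^{v,n})\Big).
\]
The $\g^{v,n}$ are stopping sequences. They increase with $n$ and equal $\one$ for large $n$, because then $V_n=0$. For $n>n_0$ we have $\tau(r^{v,n})\le\sum_{n'\ge n-1}\tau(V_{n'})$. Hence
\begin{equation}\label{e:omega}
\sum_{n\ge n_0}\omega_n\lesssim1 .
\end{equation}

Let $B\in\{A_i,A_i^*\}$ and $n\ge n_0$. Let $P=P^v_I$ be formed as in \eqref{e:P} from either $\g^{v,n}$ or $\g^{v,n-1}$. We claim that
\begin{align}
\|r^{v,n}B\|_2&\le2^{n(\frac1{p_i}-\frac12)}\omega_n^{1/2},\label{e:hs}\\
\|PB\|+\|Pr^{v,n}B\|&\lesssim2^{|j|/s}\,2^{n/p_i}.\label{e:op}
\end{align}

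The first bound is immediate from \eqref{e:dom}. For the second, $P$ is a sum of $2^{j_v}$ projections $g_L$ with $\|V_n^{1/2}g_LV_n^{1/2}\|=\|g_LV_ng_L\|\le1$. Thus $\|PV_nP\|=\|V_n^{1/2}PV_n^{1/2}\|\le2^{j_v}$. For a unit vector $h$ in the range of $P$, Jensen's inequality and \eqref{e:dom} give
\[
\|B^*h\|\le\langle|B^*|^sh,h\rangle^{1/s}\le(1+2^{j_v})^{1/s}2^{n/p_i}.
\]
This bounds $\|PB\|$. Next, $g^{v,n-1}_{k_1}$ lies below every term of both sequences. Therefore
\[
P-Pr^{v,n}=e^v_I\,g^{v,n-1}_{k_1}=e^v_I\,g^{v,n-1}_{I'}
\]
for any dyadic $I'\supset I$ of length at least $2^{k_1}$. As $\|g^{v,n-1}_{I'}B\|\le\sqrt2\,2^{n/p_i}$ by \eqref{e:dom}, we obtain \eqref{e:op}.

\subsection{Proof of \eqref{e:model}}
At each vertex insert the finite decomposition
\[
\one=\sum_{n_v\ge n_0}\boldsymbol\pi^{v,n_v},\qquad \boldsymbol\pi^{v,n}=\g^{v,n}-\g^{v,n-1}.
\]
Split the triples $(n_1,n_2,n_3)$ into six classes according to their order, breaking ties by the index of the vertex. Consider the class in which $n_u\ge n_v\ge n_w$, and write $n=n_u$, $n'=n_v$. Summing over $n_w$ leaves $\g^{w,n'}$ or $\g^{w,n'-1}$ at the vertex $w$. Call the resulting term $\Theta_{n,n'}$.

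Every projection $\pi^{u,n}_L$ lies below $r^{u,n}$. So $\Theta_{n,n'}$ is unchanged if we multiply the two operators $A_i$ adjacent to $u$ by $r^{u,n}$, on the side facing $u$. Do the same at $v$ with $r^{v,n'}$, and call the new operators $\widetilde A_i$. Now expand $\boldsymbol\pi^{u,n}$ and $\boldsymbol\pi^{v,n'}$ as differences. This writes $\Theta_{n,n'}$ as a signed sum of four Whitney forms with stopping sequences, evaluated at $(\widetilde A_1,\widetilde A_2,\widetilde A_3)$. We apply Lemma \ref{l:stopped} to each of them.

Each $\widetilde A_i$ is adjacent to $v$ or to $w$, so \eqref{e:op} gives $b_i\lesssim2^{|j|/s}2^{n'/p_i}$. By \eqref{e:hs},
\[
\|\widetilde A_i\|_2\le2^{n'(\frac1{p_i}-\frac12)}\cdot
\begin{cases}
2^{-\eps(n-n')}\omega_n^{1/2}&\text{if $\widetilde A_i$ is adjacent to $u$,}\\
\omega_{n'}^{1/2}&\text{otherwise.}
\end{cases}
\]
Among any two of the $\widetilde A_i$, at least one is adjacent to $u$. Since $\sum_i1/p_i=1$, the powers of $2^{n'}$ cancel in each product, and
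\[
|\Theta_{n,n'}|\lesssim\kappa\,2^{|j|(\frac12+\frac1s)}\,2^{-\eps(n-n')}(\omega_n+\omega_{n'}).
\]
Here $\frac12+\frac1s=1-\eps$. Summing over $n\ge n'\ge n_0$ and using \eqref{e:omega} proves \eqref{e:model}. \qed

\section{Mutual information and the proof of Lemma \ref{l:stopped}}\label{s:info}

For positive $S,T\in\mathcal N$ define
\[
H(S)=\tau\log(1+S),\qquad \I(S,T)=H(S)+H(T)-H(S+T),\qquad \chi(S)=S(1+S)^{-1}.
\]
Fix stopping sequences $\g^1,\g^2,\g^3$. For $Q\in\W$ write $a_v=P^v_{I_v}A_vP^{v+1}_{I_{v+1}}$, suppressing the dependence on $Q$. The next proposition bounds the total overlap of the two blocks that meet at a vertex.

\begin{prop}\label{p:pair}
For each vertex $v$,
\[
\sum_{Q\in\W}\ \sum_{L\in\ch_{j_v}(I_v)}\I\big(g^v_La_va_v^*g^v_L,\ g^v_La_{v-1}^*a_{v-1}g^v_L\big)\le3\kappa\big(\|A_v\|_2^2+\|A_{v-1}\|_2^2\big).
\]
\end{prop}

\subsection{Preliminaries}
We have $0\le H(S)\le\tau(S)$ and, by polar decomposition, $H(aa^*)=H(a^*a)$. We also need the following classical facts.

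\begin{lem}\label{l:H}
Let $R,S,T\in\mathcal N$ be positive and let $e\in\mathcal N$ be a projection.
\begin{itemize}
\item[(a)] $H$ is increasing, and $H(R+S+T)+H(R)\le H(R+S)+H(R+T)$. In particular, $H$ is subadditive.
\item[(b)] $0\le\tau(\chi(S)\chi(T))\le\I(S,T)\le H(S)$.
\item[(c)] $e\chi(S)e\le\chi(eSe)$.
\end{itemize}
\end{lem}

\begin{proof}
The quantity $H(R+S)-H(R)=\int_0^1\tau\big(S(1+R+tS)^{-1}\big)dt$ is nonnegative. It decreases in $R$ because inversion reverses order. This gives (a) and the last inequality in (b).

For positive invertible $F,G$, multiplicativity of the Fuglede--Kadison determinant \cite{FK} gives $\tau\log(G^{1/2}FG^{1/2})=\tau\log F+\tau\log G$. Use this with $G=1+S$ and then with $G=1+T$:
\begin{align*}
H(S+T)-H(S)&=H\big((1+S)^{-1/2}T(1+S)^{-1/2}\big)=H\big(T-T^{1/2}\chi(S)T^{1/2}\big)\\
&=H(T)+\tau\log\big(1-\chi(T)^{1/2}\chi(S)\chi(T)^{1/2}\big).
\end{align*}
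Since $-\log(1-t)\ge t$, (b) follows.

Finally, $\langle\chi(S)h,h\rangle=\min_z\big(\|h-z\|^2+\langle Sz,z\rangle\big)$. If $h=eh$, restricting $z$ to the range of $e$ gives $\langle\chi(eSe)h,h\rangle$. This proves (c).
\end{proof}

\subsection{Proof of Proposition \ref{p:pair}}
By cyclic symmetry take $v=1$. For dyadic intervals $L,J,K$ and positive $Z$, put
\[
X_J=A_1P^2_JA_1^*,\qquad Y_K=A_3^*P^3_KA_3,\qquad H_L(Z)=H(g^1_LZg^1_L)=H(Z^{1/2}g^1_LZ^{1/2}).
\]
Below, $L',J',K'$ run over the two halves of $L,J,K$. Because the sequences $\g^v$ decrease,
\[
g^1_L\le\sum_{L'}g^1_{L'},\qquad X_J\le\sum_{J'}X_{J'},\qquad Y_K\le\sum_{K'}Y_{K'} .
\]
By the first formula for $H_L$, it has the properties in Lemma \ref{l:H}(a). By the second, $H_L\le\sum_{L'}H_{L'}$.

\emph{Step 1: one box.} Let $X=\sum_{J'}X_{J'}$, $Y=\sum_{K'}Y_{K'}$ and $h=H_{L'}$. Lemma \ref{l:H}(a) gives
\[
\sum_{J',K'}h(X_{J'}+Y_{K'})\ge\sum_{J'}\big(h(X_{J'}+Y)+h(X_{J'})\big)\ge h(X+Y)+h(Y)+h(X).
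\]
Summing over $L'$ and using monotonicity, we find
\begin{equation}\label{e:eight}
\sum_{L',J',K'}H_{L'}(X_{J'}+Y_{K'})\ge H_L(X_J+Y_K)+H_L(X_J)+H_L(Y_K).
\end{equation}

A \emph{box} is a product $R=L\times J\times K$ of dyadic intervals with $|J|=|K|=2^{j_1}|L|$. Its children are the eight boxes $L'\times J'\times K'$. Define the nonnegative numbers
\begin{gather*}
\I(R)=H_L(X_J)+H_L(Y_K)-H_L(X_J+Y_K),\\
\Delta(L,J)=\sum_{L',J'}H_{L'}(X_{J'})-H_L(X_J),\qquad \Delta'(L,K)=\sum_{L',K'}H_{L'}(Y_{K'})-H_L(Y_K).
\end{gather*}
Each pair $(L',J')$ and each pair $(L',K')$ belongs to two children. Hence \eqref{e:eight} says exactly that
\begin{equation}\label{e:super}
\sum_{R'\text{ child of }R}\I(R')\le\I(R)+2\Delta(L,J)+2\Delta'(L,K).
\end{equation}

\emph{Step 2: telescoping.} Let $\mathcal B$ be the family of boxes $L\times I_2\times I_3$ with $Q\in\W$ and $L\in\ch_{j_1}(I_1)$. These are pairwise disjoint, and the sum to be estimated is $\sum_{R\in\mathcal B}\I(R)$. Fix $2^{k_+}$ larger than all side lengths in $\W$. Let $\mathcal R$ be the finite family of strict ancestors of members of $\mathcal B$ with $|J|\le2^{k_+}$, and let $\mathcal R_+$ consist of those with $|J|=2^{k_+}$.

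The families $\mathcal B$ and $\mathcal R\setminus\mathcal R_+$ are disjoint, and both consist of children of members of $\mathcal R$. Summing \eqref{e:super} over $\mathcal R$ therefore gives
\[
\sum_{R\in\mathcal B}\I(R)\le\sum_{R\in\mathcal R_+}\I(R)+2\sum_{R\in\mathcal R}\Delta(L,J)+2\sum_{R\in\mathcal R}\Delta'(L,K).
\]

Let $L\times J\times K\in\mathcal R$, and let $I\supset L$ be dyadic with $|I|=|J|$. Then $I\times J\times K$ strictly contains a member of $\W$. Thus each pair $(L,J)$ and each pair $(L,K)$ occurs at most $\kappa$ times in $\mathcal R$. Now put
\[
G_k=\sum_{|J|=2^k}\ \sum_{|L|=2^{k-j_1}}H_L(X_J).
\]
Since $H_L(X_J)\le\|e^1_LA_1e^2_J\|_2^2$, we have $0\le G_k\le\|A_1\|_2^2$. The sum of $\Delta(L,J)$ over the same pairs equals $G_{k-1}-G_k$. Hence $\sum_{\mathcal R}\Delta(L,J)\le\kappa\|A_1\|_2^2$, and likewise $\sum_{\mathcal R}\Delta'(L,K)\le\kappa\|A_3\|_2^2$. Finally, $\sum_{\mathcal R_+}\I(R)\le\kappa G_{k_+}$ by Lemma \ref{l:H}(b). \qed

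\subsection{Proof of Lemma \ref{l:stopped}}
By homogeneity assume $\|A_v\|_2=1$ for all $v$, and let $b=\max_vb_v$. Fix $Q\in\W$. The operator $U^v=U^v_Q$ is a contraction supported on $P^v_{I_v}$, so the term of $Q$ in the Whitney form is $\tau(U^1a_1U^2a_2U^3a_3)$. For $\lambda\in2^\Z$ let
\[
\theta_v(Q,\lambda)=\big\|\chi(\lambda^{-2}a_{v-1}^*a_{v-1})^{1/2}\,U^v\,\chi(\lambda^{-2}a_va_v^*)^{1/2}\big\|_2 .
\]
We claim that
\begin{equation}\label{e:mixed}
|\tau(U^1a_1U^2a_2U^3a_3)|\le10\sum_{\lambda<2b}\lambda^3\sum_{v=1}^3\theta_v(Q,\lambda)\,\theta_{v+1}(Q,\lambda).
\end{equation}

Write $a_v=\sum_{\lambda<2b}a_v^\lambda$, where $a_v^\lambda=a_v1_{(\lambda/2,\lambda]}(|a_v|)$. The series converges absolutely in norm. Expand the trace, and group the terms by the largest level $\lambda$ and the first index $v$ at which it occurs. Each group sums to
\[
\tau\big(\widetilde a_{v-1}U^v\,a_v^\lambda\,U^{v+1}\widetilde a_{v+1}U^{v+2}\big),\qquad \widetilde a_w=a_w1_{(0,\lambda_w]}(|a_w|),\quad\lambda_w\in\{\lambda/2,\lambda\}.
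\]
Let $F,F'$ be the left and right support projections of $a_v^\lambda$. The last trace is at most $\lambda\|\widetilde a_{v-1}U^vF\|_2\|F'U^{v+1}\widetilde a_{v+1}\|_2$ in modulus. By functional calculus,
\begin{gather*}
F\le5\chi(\lambda^{-2}a_va_v^*),\qquad F'\le5\chi(\lambda^{-2}a_v^*a_v),\\
\widetilde a_w\widetilde a_w^*\le2\lambda^2\chi(\lambda^{-2}a_wa_w^*),\qquad \widetilde a_w^*\widetilde a_w\le2\lambda^2\chi(\lambda^{-2}a_w^*a_w).
\end{gather*}
So the two $L^2$ norms are at most $\sqrt{10}\,\lambda\theta_v$ and $\sqrt{10}\,\lambda\theta_{v+1}$. This proves \eqref{e:mixed}.

Next put $S=\lambda^{-2}a_va_v^*$ and $T=\lambda^{-2}a_{v-1}^*a_{v-1}$. Expand $U^v$ into its $2^{j_v}$ terms. Cauchy--Schwarz, followed by parts (c) and (b) of Lemma \ref{l:H}, gives
\[
\theta_v(Q,\lambda)^2\le2^{j_v}\sum_{L}\tau\big(g^v_L\chi(S)g^v_L\cdot g^v_L\chi(T)g^v_L\big)\le2^{j_v}\sum_L\I\big(g^v_LSg^v_L,\,g^v_LTg^v_L\big),
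\]
where $L$ runs over $\ch_{j_v}(I_v)$. Proposition \ref{p:pair}, applied to the operators $A_i/\lambda$, yields
\[
\sum_{Q\in\W}\theta_v(Q,\lambda)^2\le6\kappa\,2^{j_v}\lambda^{-2}.
\]
Sum \eqref{e:mixed} over $Q$ and use Cauchy--Schwarz once more. The Whitney form is at most a constant times $\kappa2^{|j|/2}\sum_{\lambda<2b}\lambda\le4\kappa2^{|j|/2}b$. This proves Lemma \ref{l:stopped} and completes the proof of Theorem \ref{t:nc}. \qed

\section{Proof of Theorem \ref{t:sharp}}\label{s:sharp}

\subsection{Part (a)}
Let $z_k=\min\{1/t_k,1/2\}$ and $z=z_1+z_2+z_3$. If all $t_k>2$, then $z\ge1$ and all $z_k<1/2$. Otherwise $\sigma>1/2$ gives $z>1$. In both cases $p_k=z/z_k$ satisfies \eqref{e:loc} and $p_k\ge t_k$. For any such triple, \eqref{e:bound} follows from Theorem \ref{t:nc} and the inequality $\|\cdot\|_{S^{p_k}}\le\|\cdot\|_{S^{t_k}}$.

\subsection{Part (b)}
After a cyclic permutation, $1/t_2+1/t_3<1/2$. Let $\gamma$ span $\mathcal C$, and put $\delta=(1,-1,0)$ and $c=\dist(\delta,\mathcal C)/10=|\beta_1-\beta_2|/10$. Fix $\psi\in C^\infty(\Gamma)$ equal to $1$ for $|\xi|\le c$ and to $0$ for $|\xi|\ge2c$. For $N\ge1$ and $1\le a,b\le N$, let
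\[
h_{ab}=e^{2\pi iab/N},\qquad \xi^{ab}=\eta_a\gamma+4^b\delta,\qquad m_N(\xi)=\sum_{a,b=1}^N\overline{h_{ab}}\,\psi\big(4^{-b}(\xi-\xi^{ab})\big),
\]
with real numbers $\eta_a=\eta_{a,N}$ to be chosen. On the support of the term $(a,b)$, the distance to $\mathcal C$ lies between $8c4^b$ and $12c4^b$. If the $\eta_{a,N}$ are far enough apart, all these supports, for all $N$, are pairwise disjoint. Then $m=\sum_Nm_N$ satisfies \eqref{e:m}.

Take $\varphi\in\mathcal S(\R)$ with $\widehat\varphi\ge0$ supported in $[-c,c]$ and $\widehat\varphi(0)>0$, so that $\int\varphi^3>0$. Fix $N$. With $E_{ab}$ the matrix units, let
\begin{gather*}
f_1(x)=\varphi(x)\sum_{a,b}e^{2\pi i(\eta_a\gamma_1+4^b)x}E_{ab},\qquad
f_2(x)=\varphi(x)\sum_{a,b}h_{ab}\,e^{2\pi i(\eta_a\gamma_2-4^b)x}E_{ba},\\
f_3(x)=\varphi(x)\sum_ae^{2\pi i\eta_a\gamma_3x}E_{aa}.
\end{gather*}
Up to the factor $\varphi(x)$ and multiplication by diagonal unitaries, these are the matrix of ones, $\sqrt N$ times a unitary, and the identity. Their norms in $S^{t_1},S^{t_2},S^{t_3}$ are therefore $|\varphi(x)|$ times $N$, $N^{1/2+1/t_2}$ and $N^{1/t_3}$. On the other hand,
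\[
\operatorname{tr}\big(\widehat f_1(\xi_1)\widehat f_2(\xi_2)\widehat f_3(\xi_3)\big)=\sum_{a,b}h_{ab}\prod_{k=1}^3\widehat\varphi(\xi_k-\xi^{ab}_k),
\]
and $m=\overline{h_{ab}}$ on the support of the term $(a,b)$. Thus $\Lambda_m(f_1,f_2,f_3)=N^2\int\varphi^3$. Boundedness would give $N^2\lesssim N^{3/2+1/t_2+1/t_3}$ for all $N$, which is false. \qed

\section{Proof of Theorem \ref{t:umd}}\label{s:umd}

\subsection{Tree and energy estimates}
We recall what we need from \cite[Sections 2 and 3]{DLMV}, taking all energy exponents equal to $2$. The form $\Lambda_m$ lies in the convex hull of the tri-tile forms $\Lambda_\Pp=\sum_{P\in\Pp}\Lambda_{\{P\}}$, where $\Pp$ is a finite rank one collection of tri-tiles. Each $P$ has a dyadic spatial interval $I_P$, with center $c_P$. In a \emph{tree} $\T$, the intervals $I_P$ are distinct and lie in a top interval $I_\T$. Singletons are trees.

To each $k$-lacunary tree is attached a class of scalar linear \emph{tree operators} $T_\T=\sum_{P\in\T}S_P$. The kernel of $S_P$ is
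\begin{equation}\label{e:kernel}
O\big(|I_P|^{-1}u_P(x)^Nu_P(y)^N\big),\qquad u_P(x)=\big(1+|x-c_P|/|I_P|\big)^{-1},
\end{equation}
where $N$ can be fixed in advance as large as we wish. For $f$ with values in any Banach space $\X$, put
\[
\eng_k(f,\Pp)=\sup|I_\T|^{-1/2}\|T_\T f\|_{L^2(\R;\X)},
\]
the supremum being over $k$-lacunary trees $\T\subset\Pp$ and their tree operators. With $\mathrm M$ the Hardy--Littlewood maximal operator, the three lemmas of \cite[Section 3]{DLMV} give the following.
\begin{itemize}
\item[(E1)] If $\X$ is UMD, then $\eng_k(f,\Pp)\lesssim\sup_{P\in\Pp}\inf_{I_P}\mathrm M(|f|_\X)$.
\item[(E2)] Let $\X$ be a Hilbert space, $|f|_\X\le1_F$ and $s>2$. One can remove from $\Pp$ disjoint trees with $\sum|I_\T|\lesssim\eng_k(f,\Pp)^{-s}|F|$ so that the remainder has energy at most $\frac12\eng_k(f,\Pp)$.
\item[(E3)] If $\X_1,\X_2,\X_3$ are UMD and $\T$ is a tree, then $|\Lambda_\T(f_1,f_2,f_3)|\lesssim|I_\T|\prod_k\eng_k(f_k,\T)$.
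\end{itemize}

\subsection{Factoring the energy}
\begin{lem}\label{l:factor}
Let $\X$ be $q$-intermediate UMD, $2\le q<\infty$, and let $\theta=2/q$. There are a UMD space $\X^0$ and a Hilbert space $\X^1$ with the following property. For every simple $f$ with $|f|_\X\le1_F$ there are simple $f^0,f^1$ with $|f^i|_{\X^i}\le1_F$ such that, for all $k$ and $\Pp$,
\[
\eng_k(f,\Pp)\le2\,\eng_k(f^0,\Pp)^{1-\theta}\,\eng_k(f^1,\Pp)^\theta .
\]
\end{lem}

\begin{proof}
If $q=2$, take $f^0=f^1=f$. Otherwise let $\X=[\mathcal Y,\mathcal H]_\theta$. By Calder\'on's inequality \cite[Lemma 4.3.2]{BL}, there are probability measures $\nu_0,\nu_1$ on $\R$ such that
\[
|G(\theta)|_\X\le\|G(i\,\cdot)\|_{L^2(\nu_0;\mathcal Y)}^{1-\theta}\,\|G(1+i\,\cdot)\|_{L^2(\nu_1;\mathcal H)}^{\theta}
\]
for all analytic functions $G$ in the class defining $[\mathcal Y,\mathcal H]_\theta$. Let $\X^0=L^2(\nu_0;\mathcal Y)$ and $\X^1=L^2(\nu_1;\mathcal H)$.

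Write $f=\sum_a1_{E_a}x_a$ with disjoint $E_a\subset F$ and $|x_a|_\X\le1$. Choose $G_a$ of norm at most one with $G_a(\theta)=x_a/2$, and set
\[
f^0=\sum_a1_{E_a}G_a(i\,\cdot),\qquad f^1=\sum_a1_{E_a}G_a(1+i\,\cdot).
\]
Calder\'on's inequality for $G=\sum_a(T_\T1_{E_a})(x)G_a$ gives $|T_\T f|\le2|T_\T f^0|^{1-\theta}|T_\T f^1|^\theta$ pointwise. H\"older's inequality completes the proof.
\end{proof}

Assume \eqref{e:new}. Each minimum there is positive, since the other two add up to at most $1$. Choose $\alpha_k>0$ with sum $1$, and then $s>2$ close to $2$, so that
\begin{equation}\label{e:alpha}
s\alpha_k<\theta_k:=\frac2{q_k},\qquad \frac1{p_k}<z_k:=1-(s-1)\alpha_k,\qquad z_j+z_k>1\quad(j\ne k).
\end{equation}
Let $f_k$ be simple with $|f_k|_{\X_k}\le1_{F_k}$, and let $f_k^0,f_k^1$ be given by Lemma \ref{l:factor}.

\begin{lem}\label{l:local}
If $\eng_k(f_k^i,\Pp)\le\delta_k$ for $i=0,1$ and $k=1,2,3$, where $\delta_k>0$, then
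\[
|\Lambda_\Pp(f_1,f_2,f_3)|\lesssim\prod_{k=1}^3\delta_k^{1-s\alpha_k}|F_k|^{\alpha_k}.
\]
\end{lem}

\begin{proof}
We select trees using only the Hilbert-valued functions $f_k^1$. Suppose that the energy of each $f_k^1$ on the current collection is at most $(2^{-n}|F_k|)^{1/s}$. This holds initially for $n$ sufficiently negative. For each $k$ in turn, apply (E2) if this energy exceeds $(2^{-n-1}|F_k|)^{1/s}$. We remove trees with $\sum|I_\T|\lesssim2^n$, and the remainder satisfies the same hypothesis with $n+1$. Tri-tiles that are never removed have zero energy and contribute nothing, by (E3) and Lemma \ref{l:factor}.

Put $N_k=|F_k|\delta_k^{-s}$. For a tree removed at stage $n$, Lemma \ref{l:factor} gives
\[
\eng_k(f_k,\T)\le2\delta_k\min\{1,2^{-n}N_k\}^{\theta_k/s}.
\]
Since $0<\alpha_k<\theta_k/s$, there is $\eta>0$ with $\min\{1,t\}^{\theta_k/s}\le t^{\alpha_k}\min\{t,1/t\}^\eta$ for all $t>0$. By (E3) and $\sum_k\alpha_k=1$,
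\[
|\Lambda_\Pp(f_1,f_2,f_3)|\lesssim\sum_{n\in\Z}2^n\prod_{k=1}^3\delta_k\min\{1,2^{-n}N_k\}^{\theta_k/s}\lesssim\prod_{k=1}^3\delta_kN_k^{\alpha_k}.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}
The rest is the usual exceptional set argument \cite{MTT}. Fix $l\in\{1,2,3\}$ and sets $F_k$ of finite positive measure. For a large absolute constant $C$, the set
\[
\Omega=\bigcup_{k\ne l}\big\{\mathrm M1_{F_k}>C|F_k|/|F_l|\big\}
\]
has measure at most $|F_l|/2$. Suppose that $f_l$ vanishes on $\Omega$. We may take $f_l^0,f_l^1$ to vanish there too. Split $\Pp=\bigcup_{d\ge0}\Pp_d$, where $P\in\Pp_d$ if $d$ is the least nonnegative integer with $2^{d+1}I_P\not\subset\Omega$. By (E1),
\[
\eng_k(f_k^i,\Pp_d)\lesssim2^d|F_k|/|F_l|\quad(k\ne l),\qquad \eng_l(f_l^i,\Pp_0)\lesssim1 .
\]

Let $d\ge1$ and $P\in\Pp_d$. Then $f_l^i$ vanishes on $2^dI_P$, so \eqref{e:kernel} gives $|S_Pf_l^i|\lesssim2^{-(N-1)d}u_P^N$. Also $\dist(x,\Omega^c)\sim2^d|I_P|$ for $x\in I_P$. Hence the intervals of a tree $\T\subset\Pp_d$ have bounded overlap, and for $\varphi\ge0$,
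\[
\int\varphi\sum_{P\in\T}u_P^N\lesssim\sum_{P\in\T}\int_{I_P}\mathrm M\varphi\lesssim|I_\T|^{1/2}\|\varphi\|_2 .
\]
It follows that $\eng_l(f_l^i,\Pp_d)\lesssim2^{-(N-1)d}$. Take $N$ with $(N-1)(1-s\alpha_l)>2$. Applying Lemma \ref{l:local} to each $\Pp_d$ and summing over $d$, we get
\[
|\Lambda_\Pp(f_1,f_2,f_3)|\lesssim|F_l|\prod_{k\ne l}\big(|F_k|/|F_l|\big)^{z_k}.
\]

The set $\Omega$ does not depend on the model, so this estimate passes to $\Lambda_m$. It is the restricted weak type estimate, with bad index $l$, at the point $y$ with $y_1+y_2+y_3=1$ and $y_k=z_k$ for $k\ne l$. For $l=1,2,3$, these points are the vertices of the triangle $\{y:\sum_ky_k=1,\ y_k\le z_k\}$. By \eqref{e:alpha}, its interior contains $(1/p_1,1/p_2,1/p_3)$.

Restricted weak type at the vertices implies \eqref{e:bound} at all interior points with $p_1,p_2<\infty$ \cite[Section 3]{MTT}. As in \cite{HLP,DLMV}, this interpolation uses only the pointwise norms of the functions and so applies in the Banach-valued setting. If $p_1$ or $p_2$ is infinite, we apply the result just proved with that index as the output, and dualize. \qed

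\end{document}
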